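# Strategic Routing in Queueing Networks: Equilibrium Journey Times Cannot Be Computed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rush-hour traffic is commonly modelled as a network of fluid queues in which every user takes a quickest route. With one origin, one destination and a constant inflow, the equilibrium journey times are known to exist and to be unique. Whether they can be computed has remained open. In this paper, we show that they cannot. We first identify a family of networks whose equilibrium reduces to a linear system with relays, and then show that such a system can carry out the entire run of a Turing machine in bounded time. Consequently, it is undecidable whether the journey time of a given user equals a given rational number, even on one fixed acyclic graph with fixed service rates. The same holds for the steady-state journey time. Finally, for integer data, approximating either quantity within an additive error of one is EXPTIME-hard, so no polynomial-time algorithm can do it.

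## 1. Introduction

Consider commuters who leave a suburb at a steady rate and drive to a city centre. Queues form at the bottlenecks, and each driver picks a quickest route, anticipating the queues that earlier drivers will have built. A planner knows the length and capacity of every road. Can she calculate how long the trip will take? If an exact answer is too much to ask, can she get an accurate one quickly? We study these questions in the network version of the bottleneck model of Vickrey (1969), whose equilibria are called *dynamic equilibria* or *Nash flows over time*.

The paper has two main results. The first is that no algorithm computes the equilibrium journey time exactly, either for a given user or in the steady state (Theorem 2). This is not a matter of how real numbers are represented, since the answer is rational in all of our instances. The second is that additive approximation is EXPTIME-hard (Theorem 3). This excludes a polynomial-time algorithm without any complexity assumption.

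One step of the method has a parallel in the network concert queueing game of Honnappa and Jain (2011). They describe parallel fluid queues with staggered start times through the reflection map, and observe that at equilibrium the queues in use have equal cost and never idle. Each queue therefore serves a mass equal to its rate times the time since it started, and the equilibrium solves linear equations. We apply an identity of the same form at every node of a network, and run it in reverse: we choose the equations first, and then find rates and start times that enforce them. The nonlinearity comes from small streams of users who choose between two entrances to a queue.

Algorithmic work on the model has followed Koch and Skutella (2011), who construct the equilibrium one linear phase at a time. Cominetti et al. (2015) proved existence, and Kaiser (2020) computes a single phase in polynomial time on series-parallel graphs. Olver et al. (2021) proved uniqueness of journey times, and note that the phase-by-phase algorithm is not known to be finite. Cominetti et al. (2022) showed that there can be exponentially many phases. They also showed that, if the inflow is at most the minimum cut, a steady state is reached, and that a linear program gives its journey time whenever the relevant dual variable is unique. A bound on the number of phases, however, restricts only those algorithms that list the phases. NP-hardness is known for capacity design (Dahlmeier et al. 2026) and for questions about a different, myopic equilibrium (Graf and Harks 2021). We know of no published hardness result for evaluating the equilibrium of a given network.

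The closest undecidability result is that of Gamarnik and Katz (2010) on the stability of Skorokhod problems. They have an infinite horizon and a free choice of reflection matrix, whereas our networks settle in finite time and our matrices must come from flow conservation. We borrow the use of accumulating switching times for computation from Asarin and Maler (1998), and the encoding of a tape from Siegelmann and Sontag (1995).

Section 2 describes the model. Section 3 embeds relay systems in equilibria. Section 4 proves undecidability, and Section 5 treats approximation. Section 6 concludes, and the more routine proofs are in the Appendix.

## 2. The Queueing Network: Model and Equilibrium

A *network* is an acyclic directed graph, possibly with parallel arcs, in which every node lies on a path from a source $s$ to a sink $t$. Arc $e$ is a FIFO fluid queue with service rate $\mu_e>0$, followed by a transit time $\tau_e\ge0$. The network starts empty, and users enter at $s$ at a constant rate $u>0$ from time $0$. All data are rational and written in binary. We write $x^+=\max(x,0)$, $\mathbf 1$ for the all-ones vector and $\mathbf e_i$ for a unit vector. Inequalities, minima and positive parts of vectors are taken componentwise.

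Let $A_e(\theta)$ be the cumulative inflow to arc $e$ by time $\theta$, assumed absolutely continuous. The queue length is given by the reflection map,
$$Q_e(\theta)=\max_{0\le\theta'\le\theta}\big[A_e(\theta)-A_e(\theta')-\mu_e(\theta-\theta')\big].\tag{1}$$
A user who enters $e$ at time $\theta$ leaves it at time $X_e(\theta)=\theta+Q_e(\theta)/\mu_e+\tau_e$, and the cumulative outflow $O_e$ satisfies $O_e(X_e(\theta))=A_e(\theta)$. Flow is conserved at all nodes other than $s$ and $t$. The *labels*, or earliest arrival times, are
$$\ell_s(\theta)=\theta,\qquad \ell_w(\theta)=\min_{e=vw}X_e(\ell_v(\theta))\quad(w\ne s).\tag{2}$$

**Definition 1.** A flow is an *equilibrium* if, for every arc $e=vw$, almost all of the flow entering $e$ does so at times $\ell_v(\theta)$ for which $X_e(\ell_v(\theta))=\ell_w(\theta)$. The *journey time* is $J(\theta)=\ell_t(\theta)-\theta$.

We use the following known facts.

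**Proposition 1.**

(i) (Cominetti et al. 2015, Olver et al. 2021.) *An equilibrium exists, and its labels are unique. An equilibrium for the users who enter during $[0,\theta_0]$ extends to one for all users, with the same labels on $[0,\theta_0]$.*

(ii) (Koch and Skutella 2011, Cominetti et al. 2015.) *At equilibrium, the labels and the functions $F_e(\theta)=A_e(\ell_v(\theta))$, $e=vw$, are locally absolutely continuous. For almost every $\theta$, $(F_e')$ is a static $s$–$t$ flow of value $u$ with $F_e'\le\mu_e\ell_w'$. Equality holds if $\ell_w>\ell_v+\tau_e$, and $F_e'=0$ if $\ell_w<\ell_v+\tau_e$.*

(iii) (Cominetti et al. 2022.) *If $u$ is at most the minimum cut capacity, then $J$ is eventually equal to a constant $J_\infty$, the steady-state journey time.*

It is thus enough to exhibit one equilibrium. We index users by a parameter $\xi$ in a compact interval. Suppose we are given Lipschitz functions $\ell_v(\xi)$ with slopes bounded below by a positive constant, and nondecreasing Lipschitz functions $F_e(\xi)$ that vanish at the left endpoint. Call an arc $e=vw$

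- *busy from $\xi_e$* if $\ell_w-\ell_v-\tau_e$ is nonpositive before $\xi_e$, zero at $\xi_e$ and nonnegative afterwards, and
$$F_e(\xi)=\mu_e\big(\ell_w(\xi)-\ell_w(\xi_e)\big)^+;\tag{3}$$
- *free* if $\ell_w\le\ell_v+\tau_e$, with equality almost everywhere on $\{F_e'>0\}$, and $F_e'\le\mu_e\ell_v'$ almost everywhere.

Equation (3) has the same form as the no-idling identity of the concert queueing game, with $\ell_w(\xi_e)$ in the role of the service start time.

**Lemma 1.** *Suppose that every arc is busy or free. Suppose also that, for every $\xi$, $(F_e(\xi))$ is a static $s$–$t$ flow of value $u\ell_s(\xi)$, and each $w\ne s$ has an incoming arc $e=vw$ with $\ell_w\ge\ell_v+\tau_e$. Then the $\ell_v(\xi)$ are the equilibrium labels of the user who enters at time $\ell_s(\xi)$.*

The proof is given in the Appendix.

## 3. The Network as a Relay System

**Definition 2.** A *relay system* on $[0,T]$ has rational data $T>0$, $R\in\mathbb Q^{m\times m}$ and $z^0,r,K\in\mathbb Q^m$, with $K>0$. A *solution* is a Lipschitz function $x:[0,T]\to\mathbb R^m$ with $x(0)=0$ such that, with
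$$z(\xi)=z^0+r\xi+Rx(\xi),$$
we have, for each $i$ and almost every $\xi$,
$$0\le x_i'\le K_i,\qquad x_i'=0\ \text{ if }z_i>0,\qquad x_i'=K_i\ \text{ if }z_i<0.\tag{4}$$

A *signal* is a rational affine function of $(\xi,x)$, evaluated along a solution. A Lipschitz bound for a signal can be read off from $K$. To *append* relays with matrix $\tilde R$ is to add coordinates $\tilde x$ with $\tilde z=(\text{a vector of signals})+\tilde R\tilde x$. The old coordinates are unaffected, and the new matrix is block lower triangular.

For instance, let $\varphi$ be a signal with $\varphi(0)=0$. Append one relay with $\tilde z=\tilde x-\varphi$, with $\tilde K$ a Lipschitz bound for $\varphi$. The reflection map gives the solution $\tilde x(\xi)=\max_{[0,\xi]}\varphi$, which we call the *running maximum* of $\varphi$.

Condition (4) is a differential inclusion with a bounded, upper semicontinuous right-hand side whose values are nonempty, compact and convex. A solution for appended relays on an initial interval therefore always extends to $[0,T]$ (Filippov 1988, §7).

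### 3.1. Admissible Matrices

We next describe a class of matrices that a network can implement.

**Definition 3.** A *frame* is a pair $(L,D)$ of rational matrices such that:

- $L$ is $n\times n$ and upper triangular, with nonpositive off-diagonal entries and positive row and column sums;
- $D$ is $m\times n$ of rank $m$, and its $i$th row has the form $(\mathbf e_{a_i}-\mathbf e_{b_i})^\top$.

A matrix $R$, or a relay system with that matrix, is *admissible* if $\Delta_1R\Delta_2=DL^{-1}D^\top$ for some frame and some positive rational diagonal matrices $\Delta_1,\Delta_2$.

The diagonal matrices only change the units of $z$ and $x$. In algorithmic statements, an admissible matrix comes with its frame and scalings.

**Lemma 2.** *For every frame and every rational matrix $C$ with $m$ columns, there is a rational matrix $P\ge0$ with $PL^{-1}D^\top=C$.*

*Proof.* Since $L^{-1}D^\top$ has full column rank, there is a solution $P$ with entries of arbitrary sign. The row vector $\mathbf 1^\top L$ is positive, and $(\mathbf 1^\top L)L^{-1}D^\top=(D\mathbf 1)^\top=0$. Add a large multiple of it to every row of $P$. ∎

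**Lemma 3.** *The following matrices are admissible, and their frames can be found in polynomial time.*

(a) *$\begin{pmatrix}R_1&0\\C&R_2\end{pmatrix}$, where $R_1,R_2$ are admissible and $C$ is rational.*

(b) *Every rational $m\times m$ matrix whose entries are within $1/(100m)$ of those of the identity, and every rational lower triangular matrix with unit diagonal.*

(c) $R_*=\begin{pmatrix}13&13&13\\-10&13&13\\-10&-10&13\end{pmatrix}.$

The proof is given in the Appendix. By part (a), appending relays with an admissible matrix preserves admissibility.

### 3.2. Equilibrium Journey Time

**Theorem 1.** *Given an admissible relay system, one can construct in polynomial time a network whose minimum cut capacity equals $u$, and rationals $\bar\theta$, $B$ and $\gamma>0$, such that for every solution $x$,*
$$J(\theta)=B-\gamma\,x_m(T)\qquad\text{for all }\theta\ge\bar\theta.$$
*If only $z^0$ varies, within a given bounded set, then only transit times vary, and $\bar\theta,B,\gamma$ stay fixed.*

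*Proof.* **Step 1: normalization.** Change units so that $R=DL^{-1}D^\top$. By Lemma 2, there is a row vector $P\ge0$ with $PL^{-1}D^\top=-\mathbf e_m^\top$. For a small $\gamma_0>0$, replace $(L,D)$ by the frame
$$\left(\begin{pmatrix}1&-\gamma_0P\\0&L\end{pmatrix},\ \begin{pmatrix}0&D\end{pmatrix}\right),$$
and renumber its indices $1,\dots,n$. This leaves $R$ unchanged. Now $L\mathbf e_1=\mathbf e_1$, no $a_i$ or $b_i$ equals $1$, and the first row of $L^{-1}D^\top$ is $-\gamma_0\mathbf e_m^\top$.

Choose $\rho$ with $D\rho=r$ and $\rho_1=0$. Let $p_v=2+\vartheta v$, where $\vartheta>0$ is so small that $p_n\le5/2$, $Lp>0$ and $L(3\cdot\mathbf 1-p)>0$. This is possible because $L\mathbf 1>0$. Define
$$\bar K_v=\sum_{i:\,b_i=v}K_i,\qquad \alpha=Lp,\qquad\beta=L(3\cdot\mathbf 1+\rho-p)-\bar K,\qquad V(\xi)=\rho\xi+L^{-1}D^\top x(\xi).$$
Multiply $z^0,r,K,\rho,x,z$ by a common small factor, independent of $z^0$ and of the solution, so that $\beta>0$ and $|V_v'|\le1$ for all $v$. We have
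$$z=z^0+DV,\qquad V_1=-\gamma_0x_m.$$
Choose $H\ge\max(2T/\vartheta,\,3T,\,2\|z^0\|_\infty)$, and put $\Lambda=4(H+T)$. We work on $[-H,T]$, with $x=0$ and $V=0$ for $\xi\le0$. The function $f=(\xi-T-V_1)^+$ is nondecreasing with slope at most $2$, and $f(T)=\gamma_0x_m(T)$.

**Step 2: the network.** The nodes are $s$, $t$, *core* nodes $v=1,\dots,n$, a *junction* $j_i$ for each relay, and two further nodes $c$ and $o$. The table lists the arcs, and its last column gives the behaviour that we shall verify. The inflow $u$ is twelve times the total rate of the arcs in rows 3, 4, 7 and 8.

| Row | Arc | Rate | Transit time | Behaviour on $[-H,T]$ |
|---|---|---|---|---|
| 1 | $s\to v$ | $(\mathbf 1^\top L)_v$ | $0$ | busy from $-H$ |
| 2 | $v\to w$, if $L_{vw}<0$ | $-L_{vw}$ | $0$ | busy from $-H$ |
| 3 | $v\to c$ | $\alpha_v/4$ | $0$ | busy from $-H$ |
| 4 | $v\to c$ | $\beta_v/4$ | $(4-p_v)H$ | busy from $0$ |
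| 5 | $a_i\to j_i$ | $K_i$ | $(3-p_{a_i})H+z_i^0$ | free, $F=x_i$ |
| 6 | $b_i\to j_i$ | $K_i$ | $(3-p_{b_i})H$ | free, $F=K_i\xi^+-x_i$ |
| 7 | $j_i\to c$ | $K_i/4$ | $H-\min(z_i^0,0)$ | busy from $0$ |
| 8 | $1\to c$ | $1$ | $(4-p_1)H+T$ | free, $F=f$ |
| 9 | $s\to o$ | $u/2$ | $0$ | busy from $-H$ |
| 10 | $o\to c$ | $u/4$ | $0$ | busy from $-H$ |
| 11 | $o\to c$ | $u/2$ | $\Lambda/2$ | free, $F=0$ |
| 12 | $s\to c$ | $u/2$ | $\Lambda/2$ | busy from $\lambda/4-H$ |
| 13 | $c\to t$ | $u$ | $0$ | free, $F=M$ |

Here $\lambda=\Lambda/(3/2-2\omega)$, where $\omega=\mathbf 1^\top\alpha/(4u)\le1/12$. Hence $2\Lambda/3\le\lambda\le3\Lambda/4\le4H$. Flows on busy arcs are defined by (3), and $M$ is the sum of the $F_e$ over the arcs into $c$. Rows 9, 11, 12 and 13 show that the minimum cut capacity is $u$.

The proposed labels are
$$\ell_c=\ell_t=4(\xi+H),\qquad \ell_o=\ell_c/2,\qquad \ell_s=M/u,$$
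$$\ell_v=p_v(\xi+H)+(3-p_v)\xi^++V_v+f\cdot\mathbf 1_{\{v=1\}}\qquad(v=1,\dots,n).$$
The label of $j_i$ is the smaller of the two values "label of the tail plus transit time" in rows 5 and 6.

**Step 3: verification on $[-H,T]$.** We begin with conservation. The flow into core node $v$ is $L_{vv}\ell_v$, and the flow from $v$ to core node $w$ is $-L_{vw}\ell_w$. What remains at $v$ is the $v$th entry of
$$L(\ell_1,\dots,\ell_n)^\top=\alpha(\xi+H)+\beta\xi^++(\bar K\xi^++D^\top x)+f\mathbf e_1.$$
The four terms are exactly the flows in row 3, row 4, rows 5–6 and row 8. At $j_i$, inflow and outflow both equal $K_i\xi^+$. At $o$, both equal $u\ell_c/4$. At $c$, both equal $M$. So $F$ is a static flow of value $M=u\ell_s$.

For $\xi\ge0$ we have $\ell_1=p_1H+\max(3\xi+V_1,\,4\xi-T)$. Thus all core and junction labels have slopes in $[2,4]$. We now check the arcs.

*Row 2.* Let $v<w$. Then $\ell_v\le\ell_w$ for $\xi\le0$, and $\ell_w-\ell_v\ge\vartheta H-2T\ge0$ for $\xi\ge0$.

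*Rows 3, 4 and 7.* The difference between $\ell_c$ and the label of the tail is nondecreasing. It equals the transit time at the stated starting point.

*Rows 5 and 6.* For $\xi\ge0$, the arrival time through row 5 minus that through row 6 is $z_i^0+V_{a_i}-V_{b_i}=z_i$. By (4), each of these arcs carries flow only when it attains the minimum. Its flow has slope at most $K_i$, so it is free.

*Row 8.* The quantity $\ell_1+\tau_e-\ell_c$ is positive for $\xi\le0$, and equals $(T-\xi+V_1)^+$ for $\xi\ge0$. It vanishes where $f>0$, and $f'\le2\le\ell_1'$.

*Rows 1 and 9–13.* Rows 3, 4, 7 and 8 contribute at most $u\ell_c'/12$ to $M'$. Hence $\ell_c'/4\le\ell_s'\le5\ell_c'/6$. Since $\ell_c\le\Lambda$, also
$$\ell_s\le\frac{\ell_c}{12}+\frac{\ell_c}4+\frac12\Big(\ell_c-\frac{2\Lambda}3\Big)^+\le\frac{\ell_c}2=\ell_o\le\ell_v.$$
This settles rows 1, 9 and 13. Rows 10 and 11 follow from $0\le\ell_c-\ell_o\le\Lambda/2$. For row 12, the difference $\ell_c-\ell_s$ is increasing, and at $\xi=\lambda/4-H\le0$ it equals $\lambda(3/4-\omega)=\Lambda/2$.

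The incoming arcs required by Lemma 1 are supplied by rows 1, 5–6, 9, 10 and 13. So the proposed labels are the equilibrium labels. Put $\theta_T=M(T)/u$, which is at most $\bar\theta:=\Lambda/2$. The journey time increases on $[0,\theta_T]$, and
$$J(\theta_T)=\Lambda-\frac{M(T)}u=B-\frac{\gamma_0}u\,x_m(T),$$
where $B=\Lambda-(M(T)-f(T))/u$ depends on neither $x$ nor $z^0$. Undoing the changes of units gives $\gamma$.

**Step 4: later users.** We now regard the labels as functions of the entry time $\theta\ge\theta_T$, and use Proposition 1(ii). The arc in row 11 is as fast as the only arc into $o$, so it never has a queue. Thus $\ell_c-\ell_o\le\Lambda/2$, and equality holds at $\theta_T$.

At almost every $\theta$ with $\ell_c-\ell_o<\Lambda/2$, row 11 carries no flow. The other arcs into $c$ have total rate $5u/6$, so $\ell_c'\ge6/5$. Moreover, either $\ell_o=\theta$ and $\ell_o'=1$, or $\ell_o>\theta$ and $(u/2)\ell_o'\le(u/4)\ell_c'$. In both cases $\ell_c'>\ell_o'$. It follows that $\ell_c-\ell_o=\Lambda/2$ for all $\theta\ge\theta_T$.

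If $\ell_o>\theta$, then rows 9 and 12 both have queues, so $u\ge(u/2)\ell_o'+(u/2)\ell_c'=u\ell_c'$. Almost everywhere on $\{\ell_o=\theta\}$ we have $\ell_c'=1$. Hence $\ell_c(\theta)-\theta$ is nonincreasing after $\theta_T$, and attains its overall maximum at $\theta_T$.

Finally, mass $u\theta$ has entered the arc in row 13 by time $\ell_c(\theta)$. By (1),
$$J(\theta)=\max_{\theta'\le\theta}\big(\ell_c(\theta')-\theta'\big),$$
which equals $J(\theta_T)$ for all $\theta\ge\theta_T$. ∎

**Remarks.** 1. Rows 9–12 are a version of the pulse gadget of Cominetti et al. (2022). That a final arc of rate $u$ retains the effect of a pulse is also known; see the example in Dahlmeier et al. (2026, §2). Here these arcs store the value $x_m(T)$, whatever the core does afterwards.

## 4. Exact Equilibrium Analysis: Undecidability

By Theorem 1, it remains to make an admissible relay system compute. A *machine* is a deterministic Turing machine with one two-sided tape over $\{0,1\}$, filled with zeros outside the input. Its initial state is not accepting, and its unique accepting state has no transitions.

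### 4.1. Simulation of a Machine

The first lemma is a variant of the construction of Siegelmann and Sontag (1995), and is proved in the Appendix.

**Lemma 4.** *For every machine there are a rational $d\times d$ matrix $N$ with $N\mathbf 1=\mathbf 1$ and two coordinates, named $0$ and $h$, with the following property. From an input, one can compute in polynomial time a rational vector $\eta(0)$ such that the sequence $\eta(k+1)=(N\eta(k))^+$ stays in $[0,1/2]^d$ and has $\eta_0(k)=0$. Moreover, $\eta_h(k)=1/4$ if the machine accepts after exactly $k/4$ steps, and $\eta_h(k)=0$ otherwise.*

**Definition 4.** A *clock* consists of two nonnegative signals $g_0,g_1$ with $g_0(0)\ge2$, and times $0=\xi_0<\xi_1<\cdots$ that end at $T$ or converge to $T$. On *slot* $j$, the interval $[\xi_j,\xi_{j+1}]$, the signal $g_{j\bmod2}$ must have a zero, and the other signal must stay at least $60\cdot22^{-j}$.

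Given a machine, fix a rational $\varepsilon\in(0,1/484]$ with $\varepsilon\|N\|_\infty\le1/(400d)$. Here $\|N\|_\infty\ge1$ is the largest absolute row sum.

**Lemma 5.** *Fix a machine. Given an input and an admissible system with a clock, one can append relays in polynomial time so that the new system is admissible and has a solution whose last coordinate $\psi$ behaves as follows.*

- *If the input is not accepted, then $\psi\equiv0$.*
- *If it is accepted after $n$ steps and slot $16n-1$ exists, then $\psi=0$ before that slot and $\psi=\varepsilon^{16n}/4$ from its end onwards.*

*The input affects only $z^0$, which stays in a bounded set.*

*Proof.* Let $\delta=\varepsilon^4$, and define
$$\sigma_{-1}=\mathbf 1,\qquad\sigma_{2k}=\delta^k\mathbf 1,\qquad\sigma_{2k+1}=\delta^k(\mathbf 1-\eta(k))\qquad(k\ge0).$$
This sequence is positive and nonincreasing. Since $N\mathbf 1=\mathbf 1$, we have $\mathbf 1-\eta(k+1)=\min\{\mathbf 1,N(\mathbf 1-\eta(k))\}$. Treating even and odd $k$ separately gives
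$$\sigma_{k+2}=\min\{\sigma_{k+1},\,\delta N\sigma_k\}\qquad(k\ge0).\tag{5}$$

Append four groups of $d$ relays, indexed by $i$ modulo $4$. Write $Y^{(i)}=Y^{(i)}(0)-x^{(i)}$, and set
$$z^{(i)}=g_{i\bmod2}\,\mathbf 1+\varepsilon N_iY^{(i-1)}-Y^{(i)},\qquad N_1=N,\quad N_0=N_2=N_3=I.$$
The matrix of these relays is admissible by Lemma 3(b). Take every entry of their $K$ to be a Lipschitz bound for $g_0$ and $g_1$. We construct a solution in which all $z^{(i)}\ge0$ and, at the start of slot $2k$,
$$\big(Y^{(0)},Y^{(1)},Y^{(2)},Y^{(3)}\big)=\big(\varepsilon^3\sigma_{k-1},\ \sigma_{k+1},\ \varepsilon\sigma_k,\ \varepsilon^2\sigma_k\big).\tag{6}$$
The case $k=0$ defines the initial values.

In slot $j$, call a group *active* if it has the parity of $j$. Hold the other two groups constant, and for each active group put
$$Y^{(i)}(\xi)=\min\big\{Y^{(i)}(\xi_j),\ \varepsilon N_iY^{(i-1)}(\xi_j)+\underline g(\xi)\mathbf 1\big\},\qquad\underline g(\xi)=\min_{[\xi_j,\xi]}g_{j\bmod2}.\tag{7}$$
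Since $\underline g$ reaches zero, slot $2k$ takes $Y^{(0)}$ to $\varepsilon^3\sigma_k$ and $Y^{(2)}$ to $\varepsilon\sigma_{k+1}$. By (5), slot $2k+1$ then takes $Y^{(1)}$ to $\sigma_{k+2}$ and $Y^{(3)}$ to $\varepsilon^2\sigma_{k+1}$. This proves (6) by induction.

We check that this is a solution. Since $\|\sigma_k\|_\infty\le\min(1,\varepsilon^{2k-2})$, all entries of the $Y^{(i)}$ lie in $(0,\varepsilon^k]$ during slots $2k$ and $2k+1$. So every entry of $z^{(i)}$ in an inactive group is at least $60\cdot22^{-2k-1}-2\varepsilon^k>0$. Each active group starts its slot with $z^{(i)}\ge0$, either because it was inactive in the previous slot or because $g_0(0)\ge2$. Formula (7) is then the one-dimensional reflection map in each coordinate, and it satisfies (4). If there are infinitely many slots, the solution extends to $T$ by continuity.

Now consider the signal $\varphi=Y^{(1)}_0-Y^{(1)}_h$. It is constant on even slots. On slot $2k+1$, (5) and (7) give
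$$Y^{(1)}=\min\{\sigma_{k+1},\ \sigma_{k+2}+\underline g\,\mathbf 1\}.$$
Coordinates $0$ and $h$ agree in every $\sigma_k$, with one exception: if the machine accepts after $n$ steps, their difference in $\sigma_{8n+1}$ is $\varepsilon^{16n}/4$. Thus $\varphi\equiv0$ if the input is not accepted. Otherwise $\varphi$ vanishes before slot $16n-1$, equals $\varepsilon^{16n}/4$ at the end of that slot, and never exceeds this value. Append the running maximum $\psi$ of $\varphi$.

The input enters only through $Y^{(1)}(0)\in[0,1]^d$. ∎

### 4.2. A Clock with Infinitely Many Slots

The clock is a spiral that reaches the origin in finite time. Spirals of this kind are familiar in oblique reflection problems (Bernard and El Kharroubi 1991). We need one with an admissible matrix and rational data.

**Lemma 6.** *There is an admissible system of three relays that has a clock with infinitely many slots.*

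*Proof.* Take $R=R_*$, $r=-R_*\mathbf 1$, $K=2\cdot\mathbf 1$, $z^0=(1716,1100,0)$ and $T=440/7$. Where no coordinate of $z$ vanishes, (4) says that $z'=-R_*\operatorname{sgn}(z)$. The following is therefore a solution on $[0,60]$.

| Interval | $\operatorname{sgn}z$ | $z'$ | $z$ at the right endpoint |
|---|---|---|---|
| $[0,44]$ | $(+,+,+)$ | $(-39,-16,7)$ | $(0,396,308)$ |
| $[44,55]$ | $(-,+,+)$ | $(-13,-36,-13)$ | $(-143,0,165)$ |
| $[55,60]$ | $(-,-,+)$ | $(13,-10,-33)$ | $(-78,-50,0)$ |

Thus $z(60)=-z(0)/22$. Put $\xi_j=T(1-22^{-j})$, so that $\xi_1=60$. Continue the solution by
$$z(\xi_j+22^{-j}\xi)=(-1/22)^jz(\xi)\quad(0\le\xi\le60),\qquad z(T)=0.$$
On slot $0$ we have $0\le z_3\le21(T-\xi)$, with equality on the right at $\xi=55$. We also have $21(T-\xi)\ge60$ there. By self-similarity, $g_0=21(T-\xi)-z_3$ and $g_1=21(T-\xi)+z_3$ form a clock. ∎

**Theorem 2.** *There are a fixed acyclic graph with fixed service rates, a fixed inflow rate equal to its minimum cut capacity, and fixed rationals $\bar\theta$ and $B$, for which the following problem is undecidable: given rational transit times, decide whether $J(\bar\theta)=B$. It remains undecidable under the promise that $J(\bar\theta)$ is rational, is at most $B$, and equals $J_\infty$.*

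*Proof.* Fix a machine whose set of accepted inputs is undecidable. Apply Lemma 5 to the clock of Lemma 6, and then apply Theorem 1. Only the transit times depend on the input, and $J(\bar\theta)=J_\infty=B-\gamma\psi(T)$. Every slot exists, so $\psi(T)$ is a positive rational if the input is accepted, and zero otherwise. ∎

**Remarks.** 2. The time at which the first $u\bar\theta$ units of flow have reached the sink is $\bar\theta+J(\bar\theta)$. So the equilibrium makespan cannot be computed exactly either.

3. The linear program of Cominetti et al. (2022) can leave an interval of candidates for $J_\infty$. Theorem 2 shows that no algorithm can select the right one in general.

## 5. Approximate Equilibrium Analysis: An Exponential Lower Bound

The gap $\gamma\psi(T)$ above shrinks exponentially with the running time of the machine, so one might hope that it is irrelevant in numerical work. We now show that the network can amplify it. We need a periodic clock, which we obtain by repeated frequency doubling, as in the exponential example of Cominetti et al. (2022).

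**Lemma 7.** *Let $T\ge16$ be a power of two. In time polynomial in $\log T$, one can construct an admissible system on $[0,T]$ that has a solution with the following property. Every continuous $16$-periodic function that is rational at the integers and affine between them is a signal.*

The proof is given in the Appendix. Let $g_0$ and $g_1$ be such functions, equal to $60$ at all integers of a period except that $g_0(6)=g_1(14)=0$. They form a clock with even slots $[16k,16k+12]$ and odd slots $[16k+12,16k+16]$. Apply Lemma 5 to this clock. The resulting signal $\psi$ changes, if at all, only in the last quarter of a single period.

**Lemma 8.** *One can append four more relays so that the system is admissible and has a solution whose last coordinate $x_m$ behaves as follows. If the input is not accepted, then $x_m(T)=0$. If it is accepted after $n$ steps and $T\ge300\,n\log_2(1/\varepsilon)$, then $x_m(T)>1/45$.*

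*Proof.* Divide each period into four quarters of length $4$. For $i=1,2,3$, define two continuous functions that are affine between integers.

- $\bar z_i$ takes the values $1,0,0,1,1$ at the five integer points of every $i$th quarter, and equals $1$ outside these quarters.
- $\bar x_i$ starts at $0$, rises by $1$ in the second unit interval of every $i$th quarter, and is constant elsewhere.

Both are signals, since $\bar z_i$ and $\bar x_i-\xi/16$ are periodic. With $\hat R=R_*/13$, append three relays with $K=\mathbf 1$ and
$$z=\bar z+\hat Ry,\qquad y=x-\bar x+\psi\,\mathbf e_3.$$
In this proof, $x$ and $z$ refer to these three relays. The fourth relay is the running maximum of $y_2+y_3$. The system is admissible by Lemma 3.

As long as $\psi=0$, a solution is $x=\bar x$, $y=0$. This settles the case of an input that is not accepted.

Now suppose the input is accepted. We first construct a solution on an $i$th quarter, $i\le3$. Let $\Delta$ be the value of $-(\hat Ry)_i$ at its start, and suppose that $|\Delta|\le1$. Hold the other two relays constant. At time $a\in[0,4]$ into the quarter, let $x_i$ have increased by $(\Delta+\min(a,2)-1)^+$.

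The increase of $\bar x_i$ is $(\min(a,2)-1)^+$. This increase minus $\bar z_i$ equals $a-1$ for $a\le2$, and is at most $1$ afterwards. So $z_i\ge0$, and $x_i$ grows only when $z_i=0$. Moreover, $y_i$ moves monotonically, by a total of $\Delta$. The other two coordinates of $z$ are nonnegative provided that $\|y\|_\infty\le1/3$.

In every fourth quarter we hold $x$ constant, which is valid under the same bound on $y$. This covers the quarter in which $\psi$ rises, and gives $y=(0,0,\varepsilon^{16n}/4)$ at time $128n$.

Put $\kappa=10/13$. While these bounds hold, each later period performs, in order, the assignments
$$y_1\leftarrow-(y_2+y_3),\qquad y_2\leftarrow\kappa y_1-y_3,\qquad y_3\leftarrow\kappa(y_1+y_2).$$
Suppose a period starts with $y_2y_3\ge0$ and $|y_1|\le S:=|y_2+y_3|\le1/9$. If $y_2,y_3\ge0$, the new values satisfy
$$y_1=-S,\qquad -2S\le y_2\le-\kappa S,\qquad-3S\le y_3\le-\kappa(1+\kappa)S.$$
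The other sign is symmetric. Hence $|\Delta|\le4S\le1$ and $\|y\|_\infty\le3S\le1/3$ throughout the period, as required. At its end, $y_2$ and $y_3$ again have a common sign, and $|y_1|\le|y_2+y_3|$. The sum $y_2+y_3$ has changed sign, and its modulus has been multiplied by a factor between $\kappa(2+\kappa)>2$ and $5$.

So within $\lceil16n\log_2(1/\varepsilon)\rceil$ periods after time $128n$, some period starts with $1/45<S\le1/9$. At the start or the end of that period, $y_2+y_3>1/45$. This happens before time $T$. Extend the solution to $[0,T]$ in any way. The running maximum then exceeds $1/45$ at $T$. ∎

**Theorem 3.** *Consider acyclic networks with integer data and inflow equal to the minimum cut capacity, given together with integers $\bar\theta$ and $B$. It is EXPTIME-hard to distinguish $J(\bar\theta)=J_\infty=B$ from $J(\bar\theta)=J_\infty\le B-3$. In particular, no polynomial-time algorithm approximates $J(\bar\theta)$ or $J_\infty$ within an additive error of $1$.*

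*Proof.* Let a language in EXPTIME be given. After a fixed encoding of its words, it is decided by a machine in at most $2^{q(k)}$ steps on words of length $k$, for some polynomial $q$. Take $T$ to be the least power of two that is at least $300\cdot2^{q(k)}\lceil\log_2(1/\varepsilon)\rceil$.

Apply Lemmas 7, 5 and 8, and then Theorem 1. Since $\log T$ is polynomial in $k$ and Lemma 3(a) is used only four times, the construction takes polynomial time. The value $J(\bar\theta)=J_\infty$ equals $B$ for a word outside the language, and is less than $B-\gamma/45$ for a word in it.

Multiplying $u$ and all service rates by a constant leaves the labels unchanged. Multiplying all transit times by $a$ replaces $J(\theta)$ by $aJ(\theta/a)$. Two such multiplications, by integers of polynomial length, make all data integral and the gap at least $3$. The last claim follows from $\mathrm P\ne\mathrm{EXPTIME}$ (Hartmanis and Stearns 1965). ∎

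**Remarks.** 4. The integers in Theorem 3 are exponentially large. The theorem excludes algorithms that are polynomial in the input size and the number of digits requested. It does not exclude approximation within a fixed relative error.

## 6. Conclusions

We have shown that a network of fluid queues with one origin, one destination and constant inflow can implement any admissible relay system at equilibrium, and can store the output in its steady-state journey time. As a result, equilibrium journey times cannot be computed exactly, and approximating them additively is EXPTIME-hard.

Three questions remain. We have given no upper bound on the cost of additive approximation. The complexity of approximation within a constant factor is open. Finally, our networks are not series-parallel, and it would be useful to know which topologies allow an exact algorithm.

## Appendix

### Proof of Lemma 1

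For $e=vw$, define $A_e(\ell_v(\xi))=F_e(\xi)$, and extend $A_e$ by constants outside the range of $\ell_v$. If $e$ is free, its inflow rate never exceeds $\mu_e$, so $Q_e=0$.

If $e$ is busy, put $q=\ell_w-\ell_v-\tau_e$. There is no inflow before time $\ell_v(\xi_e)$. For $\xi_e\le\xi'\le\xi$,
$$F_e(\xi)-F_e(\xi')-\mu_e\big(\ell_v(\xi)-\ell_v(\xi')\big)=\mu_e\big(q(\xi)-q(\xi')\big).$$
Since $q(\xi_e)=0\le q(\xi')$, equation (1) gives $Q_e(\ell_v(\xi))=\mu_eq(\xi)$ for $\xi\ge\xi_e$.

In both cases, $X_e(\ell_v)=\max(\ell_w,\ell_v+\tau_e)$. The hypothesis on incoming arcs now gives (2), which determines the labels because the graph is acyclic.

Moreover, $X_e(\ell_v)=\ell_w$ holds $dF_e$-almost everywhere, which is the equilibrium condition. It also shows that $dO_e$ is the image of $dF_e$ under $\ell_w$. For an arc $e'$ leaving $w$, $dA_{e'}$ is the image of $dF_{e'}$ under the same map. Conservation of $F$ therefore gives conservation in real time, with inflow rate $u$ at $s$. The claim follows from Proposition 1(i). ∎

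### Proof of Lemma 3

(a) After diagonal scaling, we may assume that $R_k=D_kL_k^{-1}D_k^\top$ for $k=1,2$. Let $D_2^\dagger$ be a rational right inverse of $D_2$. By Lemma 2, there is $P\ge0$ with $PL_1^{-1}D_1^\top=L_2D_2^\dagger C$. For small $\epsilon>0$,
$$L=\begin{pmatrix}L_2&-\epsilon P\\0&L_1\end{pmatrix},\qquad D=\begin{pmatrix}0&D_1\\D_2&0\end{pmatrix}$$
is a frame, and $DL^{-1}D^\top=\begin{pmatrix}R_1&0\\\epsilon C&R_2\end{pmatrix}$. A diagonal conjugation removes the factor $\epsilon$.

(b) Write $R=I+E$. Let $\epsilon=1/(12m)$, and let $U$ have ones strictly above the diagonal and zeros elsewhere. Put $L_1=I-\epsilon U$, $L_2=I-\epsilon U^\top$ and
$$W=L_1+L_2-\tfrac32L_1RL_2=\tfrac12I+\tfrac\epsilon2(U+U^\top)-\tfrac32\big(\epsilon^2UU^\top+L_1EL_2\big).$$
The entries of $E$ have modulus at most $\epsilon/8$. So the entries of the last term have modulus at most $\frac32\big(\frac\epsilon{12}+(\frac{13}{12})^2\frac\epsilon8\big)<\frac\epsilon2$. Hence $W\ge0$, and its row and column sums are at most $\frac12+m\epsilon=\frac7{12}$. Those of $L_1$ and $L_2$ are at least $\frac{11}{12}$. Therefore
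$$L=\begin{pmatrix}L_1&-W\\0&L_2\end{pmatrix},\qquad D=\begin{pmatrix}I&-I\end{pmatrix}$$
is a frame, once the last $m$ indices are listed in reverse order. It satisfies
$$DL^{-1}D^\top=L_1^{-1}(L_1+L_2-W)L_2^{-1}=\tfrac32R.$$
A lower triangular matrix with unit diagonal reduces to this case by conjugation with $\operatorname{diag}(a,a^2,\dots,a^m)$ for a small $a>0$.

(c) Let $(\pi_1,\pi_2,\pi_3)=(20,21,22)$ and $\pi_{i+3}=\frac{23}{20}\pi_i$, so that $\pi_1<\dots<\pi_6$. Let $L$ be the $6\times6$ matrix with unit diagonal, $L_{v,v+1}=-\pi_v/\pi_{v+1}$, and zeros elsewhere. Its row and column sums are positive, and $(L^{-1})_{vw}=\pi_v/\pi_w$ for $w\ge v$. With $a_i=i$ and $b_i=i+3$,
$$(DL^{-1}D^\top)_{ik}=\frac{\pi_i}{\pi_k}\Big(2\cdot\mathbf 1_{\{k\ge i\}}-\frac{20}{23}\Big)=\frac2{23}\,\frac{\pi_i}{\pi_k}\,(R_*)_{ik}.$$

All of these steps use only rational linear algebra and constants of polynomial bit length. ∎

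### Proof of Lemma 4

Split the tape into the part to the left of the head and the part that begins at the head. Encode each part $b_1b_2\cdots$, read outwards, as
$$S=\sum_{i\ge1}(2b_i+1)4^{-i}\in[1/3,1].$$
These numbers are rational, and $b_1=(4S-2)^+-(4S-3)^+$. Encode the state by a unit vector $q$, and carry a coordinate equal to $1$, so that affine maps become linear.

A *case* consists of a non-halting state and the two leading bits. In each case, the new value of either part is an affine function $\phi(S)$ of its old value. It arises by deleting the leading digit, by inserting one, or by rewriting the leading digit and then inserting one. Every such $\phi$ is at most $3$ on $[0,1]$.

One step of the machine is a composition of four maps of the form $v\mapsto(Gv)^+$, with $G$ a rational matrix. Each map also copies the coordinates that are still needed.

1. Compute $(4S-2)^+$ and $(4S-3)^+$ for both parts.
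2. Compute the indicator $\chi=(\chi_1+\chi_2+\chi_3-2)^+$ of each case. Here $\chi_1,\chi_2,\chi_3$ indicate that the state and the two bits match, and they are linear in the available coordinates.
3. For each case and each part, compute $(\phi(S)-3(1-\chi))^+=\chi\,\phi(S)$.
4. Sum over the cases to get the new state vector and the new parts.

One step after halting, the state vector and both parts become zero, and they stay zero. All values lie in $[0,2]$.

Give each of the four stages its own group of coordinates, and let $N$ apply the four matrices cyclically. Start with $1/4$ times the initial configuration in the first group, and zeros elsewhere. By positive homogeneity, the first group holds $1/4$ times the $n$th configuration at time $4n$, and is zero at all other times. Let $h$ be its accepting-state coordinate.

Finally, add a coordinate $0$ with initial value $0$ and row $\mathbf e_0^\top$. It stays zero, so the rest of its column can be chosen freely. Choose it so that $N\mathbf 1=\mathbf 1$. ∎

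### Proof of Lemma 7

Let $w_P(\xi)$ be the distance from $\xi$ to $2P\mathbb Z$. Let $\zeta_+$ be the continuous $2P$-periodic function with $\zeta_+(0)=0$ and slopes $2/3$, $-4/3$ and $0$ on $[0,P]$, $[P,3P/2]$ and $[3P/2,2P]$. Put $\zeta_-(\xi)=\zeta_+(\xi+P)$.

Both functions are nonnegative. The function $\zeta_\pm\mp w_P+\xi/3$ has slope $0$ where $\zeta_\pm>0$, and slope $4/3$ elsewhere. So if $w_P(\xi+a)$ is a signal, two appended relays with identity matrix, $K_i=2$ and
$$z_\pm=\text{constant}\pm w_P(\xi+a)-\xi/3+x_\pm$$
have the solution $z_\pm=\zeta_\pm(\xi+a)$, where the constants are chosen to match at $\xi=0$. Comparing slopes and values at $0$ gives
$$w_{P/2}=P-\tfrac32(\zeta_++\zeta_-).$$
Thus $w_{P/2}(\xi+a)$ is a signal as well.

For $a\in\{0,\dots,15\}$ we have $w_{2T}(\xi+a)=\xi+a$ on $[0,T]$. Repeated halving makes $w_P(\xi+a)$ a signal for all these $a$ and all $P\in\{1,2,4,8\}$. This uses $O(\log T)$ relays, with data of polynomial length. Their matrix is lower triangular with unit diagonal, and so is admissible.

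It remains to show that these waves and the constants span the required functions. A $2P$-periodic function is the sum of a $P$-periodic function and a function $g$ with $g(\xi+P)=-g(\xi)$. If $g$ is affine between integers, then a rational combination of the functions $w_P(\xi+a)-P/2$, $0\le a<P$, has the same jumps in slope as $g$. The difference is affine and antiperiodic, hence zero. Applying this for $P=8,4,2,1$ leaves a $1$-periodic function that is affine between integers, which is a constant. ∎
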